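\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\lan}{\langle}
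\newcommand{\ran}{\rangle}
\newcommand{\no}{\noindent}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The mass gap of Landau-Ginzburg models]{The massive Landau-Ginzburg models of Cecotti and Vafa have a mass gap at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}\label{intro}

S.~Cecotti and C.~Vafa (\cite{CeVa91},\cite{CeVa93}) found the $tt^\ast$ equations by studying the ground states of two-dimensional quantum field theories with $(2,2)$ supersymmetry. Their basic example is the Landau-Ginzburg (or Wess-Zumino) model of a polynomial $W$ on $\C^N$. On a circle of length $L$ its Hamiltonian is, formally,
\[
H=\int_0^L\bigl(|\pi|^2+|\phi'|^2+|\p W(\phi)|^2+\text{fermionic terms}\bigr)\,dx .
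\]
For the $A_n$ model
\begin{equation}\label{An}
W=\tfrac1{n+1}\phi^{n+1}-t\phi\qquad(n\ge2)
\end{equation}
the $tt^\ast$ equations become a Toda lattice with opposite sign, and the field theory is expected to select a solution with $w_i\to0$ at infinity. Guest and Lin \cite{GuLi14} proved that such global solutions exist when there are two unknown functions. The general case has since been settled (\cite{Mo14},\cite{GuItLi23}).

The boundary condition at infinity comes from a statement about the field theory: {\em if the critical points of $W$ are nondegenerate, then the theory is massive.} That is, there is one vacuum for each critical point, and all other states are separated from the vacua by a gap which does not close as $L\to\infty$. The description of the solutions by solitons and the classification programme of \cite{CeVa93} start from this statement, and ``massive'' has even become a synonym for ``semisimple'' (see \cite{Du93}). Nondegeneracy, however, is a property of the classical potential. It has no evident bearing on the spectrum once the fluctuations of $\phi$ exceed the distance between the critical points.

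In this article we prove the statement, with no restriction on the coupling. We allow any number of fields and any polynomial which satisfies a growth condition; for one field this means any polynomial of degree at least three. We show that the energy levels $E_1(L)\le E_2(L)\le\cdots$ converge when the ultraviolet cutoff is removed (Theorem \ref{torus} and Definition \ref{levels}). The main result (Theorem \ref{main}) is that, if $W$ has $\nu$ critical points, all nondegenerate, then there is $m>0$ such that
\[
E_1(L)=\dots=E_\nu(L)=0,\qquad E_{\nu+1}(L)\ge m
\]
for all large $L$. For (\ref{An}) this covers every $t\ne0$, however close to the critical theory at $t=0$.

For one field, the model on a fixed circle was constructed by Jaffe, Lesniewski and Weitsman, who also computed its Witten index (\cite{JaLeWe87},\cite{JaLeWe88},\cite{JaLe88}). Estimates uniform in the volume were obtained by Janowsky and Weitsman (\cite{JaWe91},\cite{JaWe91a}) from a cluster expansion. That method applies to $\hbar^{-2}W(\hbar\phi)$ with $\hbar$ small, which for (\ref{An}) means $|t|$ large. An account of this work from the viewpoint of $tt^\ast$ geometry is given in \cite{Ri04}. We know of no earlier proof of a mass gap outside the weak coupling region. Recently Xu \cite{Xu26} has given an argument which derives a gap from the chiral ring in four-dimensional super Yang-Mills theory, assuming the existence of the theory together with certain operator identities and bounds. That argument and ours both use the fact that a supercharge has norm $O(\sqrt E)$ on states of energy $E$. They are otherwise different, and our result is unconditional.

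The proof is a continuity argument along the family $W(e^s\phi)$, which is weakly coupled as $s\to-\infty$. It has two main ingredients.

The first is that a change of $s$ amounts to a change of the K\"ahler metric, a so-called D-term. Physicists regard such changes as irrelevant at long distances (\cite{VaWa89},\cite{CeVa91}). We turn this into an inequality: each low level satisfies $|dE/ds|\le CLE^2$. Thus $1/(LE)$ is Lipschitz in $s$, uniformly in $L$.

The second is a finite-size criterion: a gap larger than a constant times $(\log L)/L$ on a few consecutive scales persists on all larger scales. We prove it by exchanging space and time on a torus and doubling the size. Such doubling arguments were used for spin chains in \cite{OA26}, and were extended to fermions and to vacua related by a symmetry in \cite{Gr26}. Our vacua need not be related by a symmetry. We use instead the exact vanishing of their energy, and a comparison between periodic and antiperiodic fermions which follows from spectral flow and convexity.

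When the two ingredients are applied alternately, the $j$-th round advances $s$ by a constant times $1/j$. The harmonic series diverges, so every coupling is reached. No cluster expansion is needed, even at the starting point.

The result has some limits. The constant $m$ is not explicit. We prove a gap uniform in the volume, but do not verify the Wightman axioms for an infinite-volume limit, and do not derive the $tt^\ast$ equations themselves. We also need a cutoff which preserves all four supercharges. It differs from the cutoff of \cite{JaLeWe88}, so we construct the model independently, and we do not compare the two regularizations.

The model is defined in section \ref{model}, and the mass gap is proved in section \ref{gap}. Section \ref{tt} gives the consequences for correlation functions and for the boundary condition of the $tt^\ast$ equations. The ultraviolet cutoff is removed in the appendix (section \ref{appendix}).

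\section{Landau-Ginzburg models on a circle}\label{model}

We write $\p^rW$ for the tensor of $r$-th derivatives of $W$.

\begin{definition}\label{confining}
A polynomial $W$ on $\C^N$ is {\em confining} if there are $M$ and $\theta\in(0,1)$ such that
\[
|\phi|+\textstyle\sum_{r\ge2}|\p^rW(\phi)|\le M(1+|\p W(\phi)|)^\theta\quad\text{for all }\phi\in\C^N.
\]
It is {\em Morse} if all its critical points are nondegenerate.
\end{definition}

If $W$ is confining, then $\p W$ is a proper polynomial map, so the critical set is finite and nonempty. A polynomial of degree at least three is confining if its top homogeneous part has an isolated critical point. A sum of confining polynomials in disjoint sets of variables is confining. We put
\[
W^s(\phi)=W(e^s\phi),\qquad W_\hbar(\phi)=\hbar^{-2}W(\hbar\phi),
\]
and denote by $W^{[p]}$ the quadratic term of the Taylor series of $W$ at a critical point $p$.

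We use a sharp momentum cutoff, which is well known to respect supersymmetry (cf.\ \cite{KaSu10}). For an integer $\ka\ge2$, let $V_\ka$ be the space of trigonometric polynomials $\phi:\R/L\Z\to\C^N$ with frequencies $k\in\frac{2\pi}L\{-\ka,\dots,\ka\}$. Let $\Pi_\ka$ be the orthogonal projection onto $V_\ka$. Write $\phi=\sum z_je_j$, where $e_j$ is $L^{-1/2}e^{ik_jx}$ times a standard basis vector, and put
\[
\cW(z)=\int_0^LW(\phi(x))\,dx,\quad \p_j=\p/\p z_j,\quad \cW_j=\p_j\cW,\quad \cW_{jl}=\p_j\p_l\cW .
\]
Let $a_j,b_j$ be fermionic annihilation operators on a Fock space $\mathcal F$. The words {\em even} and {\em odd} refer to $\Gamma=(-1)^{\sum(a_j^\ast a_j+b_j^\ast b_j)}$. On $\mathcal F$-valued functions on $V_\ka$ we define
\begin{align*}
Q_+&=\textstyle\sum_j\bigl(a_j(\p_j+k_j\bar z_j)+b_j^\ast\overline{\cW_j}\bigr),\\
Q_-&=\textstyle\sum_j\bigl(b_j(\p_j-k_j\bar z_j)-a_j^\ast\overline{\cW_j}\bigr),\\
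P&=\textstyle\sum_jk_j(z_j\p_j-\bar z_j\bar\p_j-a_j^\ast a_j-b_j^\ast b_j),\\
H&=\textstyle\sum_j\bigl(-\p_j\bar\p_j+k_j^2|z_j|^2+|\cW_j|^2+k_j(b_j^\ast b_j-a_j^\ast a_j)\bigr)\\
&\qquad+\textstyle\sum_{j,l}\bigl(\cW_{jl}\,a_jb_l+\overline{\cW_{jl}}\,b_l^\ast a_j^\ast\bigr),\\
K&=\textstyle\sum_j|z_j|^2-\frac{NL}{2\pi}\log(\ka/L).
\end{align*}
We call $Q_\pm,Q_\pm^\ast$ the supercharges. The operator $H$ is the usual Hamiltonian restricted to $V_\ka$, with no counterterms, and $K$ is the Wick ordered integral of the K\"ahler potential $|\phi|^2$.

\begin{proposition}\label{algebra}
(1) We have $\{Q_\pm,Q_\pm^\ast\}=H\pm P$, and all other anticommutators of supercharges vanish. Hence $H$ commutes with the supercharges, and for smooth compactly supported $v$,
\begin{equation}\label{squares}
2\lan v,Hv\ran=\|Q_+v\|^2+\|Q_+^\ast v\|^2+\|Q_-v\|^2+\|Q_-^\ast v\|^2.
\end{equation}

(2) If a dot denotes $d/ds$ in the family $W^s$, then
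\begin{equation}\label{Dterm}
\dot H=\{Q_-,[Q_-^\ast,\{Q_+,[Q_+^\ast,K]\}]\}+\text{\rm adjoint}.
\end{equation}
\end{proposition}

\begin{proof}
(1) The operators $D_j^\pm=\p_j\pm k_j\bar z_j$ commute with each other and with antiholomorphic functions. They satisfy $[D_j^\pm,(D_l^\pm)^\ast]=\pm2k_j\de_{jl}$ and $[D_j^+,(D_l^-)^\ast]=0$. Hence $Q_\pm^2=0$, and $\{Q_+,Q_-^\ast\}=0$ by the symmetry of $\cW_{jl}$. Also $\{Q_+,Q_-\}=-2\sum k_j\overline{z_j\cW_j}$, which vanishes because $\cW$ is invariant under translations of the circle. Next,
\begin{align*}
\{Q_+,Q_+^\ast\}&=\textstyle\sum_j\bigl((D_j^+)^\ast D_j^++2k_ja_ja_j^\ast+|\cW_j|^2\bigr)\\
&\qquad+\textstyle\sum_{j,l}(\cW_{jl}a_jb_l+\text{adjoint}).
\end{align*}
This is $H+P$, as $\sum k_j=0$. The computation for $Q_-$ is the same. Each supercharge commutes with both $H+P$ and $H-P$ by these relations.

(2) We have $[Q_+^\ast,K]=-\sum a_j^\ast z_j$. Its anticommutator with $Q_+$ is
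\[
Y=-\textstyle\sum_j(z_j\p_j+k_j|z_j|^2+a_ja_j^\ast).
\]
This commutes with $b_j^\ast(D_j^-)^\ast$, so
\[
[Q_-^\ast,Y]=-\textstyle\sum_ja_j\bigl(1+\sum_lz_l\p_l\bigr)\cW_j=\dot Q_-^\ast .
\]
Now differentiate $H-P=\{Q_-,Q_-^\ast\}$.
\end{proof}

For $\al\in\pi\Z$ and $\mu\in\{0,1,-1\}$, let $H_\ka(\al,\mu)$ be the operator
\begin{equation}\label{twisted}
H-\frac\al L\sum_j(a_j^\ast a_j+b_j^\ast b_j-1)+\frac{N\al^2}{2\pi L}+\mu K
\end{equation}
with Dirichlet conditions on the bounded convex domain
\[
\Omega_\ka=\{\phi\in V_\ka:\ \sup|\phi|<R_\ka\},\qquad R_\ka=(\log\ka)^2 .
\]
It is self-adjoint, has compact resolvent, and commutes with $\Gamma$. The boundary spares us a study of the cutoff potential at infinity, and disappears in the limit. We write $H_\ka(\al)=H_\ka(\al,0)$ and $H_\ka=H_\ka(0)$. By (\ref{squares}), $H_\ka\ge0$. The value $\al=\pi$ describes antiperiodic fermions. Rescaling the circle gives a unitary equivalence
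\begin{equation}\label{scaling}
L\,H_\ka(\al)\ \text{for }(W,L)\quad\cong\quad H_\ka(\al)\ \text{for }(LW,1).
\end{equation}

For $T>0$ we put
\[
Z^\ka_{\al,\pi}(L,T)=\Tr e^{-TH_\ka(\al,\mu)},\qquad Z^\ka_{\al,0}(L,T)=\Tr\Gamma e^{-TH_\ka(\al,\mu)} .
\]
The second trace will be used only when $\al\notin2\pi\Z$. The notation $O(\ka^{-\infty})$ means $O(\ka^{-r})$ for every $r$. The following theorem is proved in the appendix.

\begin{theorem}\label{torus}
Let $W$ be confining, or let $W$ be a nondegenerate quadratic form and $\mu=0$. Fix $L,T>0$.

(1) The limit $Z_{\al,\be}(L,T)=\lim_{\ka\to\infty}Z^\ka_{\al,\be}(L,T)$ exists. For the family $W^s$, with $s$ in a compact interval, the convergence is uniform and the limits are bounded. If $W$ is quadratic, the same limit is obtained with $V_\ka$ in place of $\Omega_\ka$.

(2) We have $Z_{\al+2\pi,\be}=Z_{\al,\be}$, and
\[
Z_{0,\pi}(L,T)=Z_{\pi,0}(T,L),\qquad Z_{\pi,\pi}(L,T)=Z_{\pi,\pi}(T,L).
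\]

(3) Let $u$ be a normalized eigenfunction of $H_\ka$ with eigenvalue at most $1$. For the probability measure $|u|^2dz$, the set $\{\sup|\phi|\ge R_\ka/2\}$ has mass $O(\ka^{-\infty})$. If $k_j=0$, then each moment of $z_j$ is $O(1)$, and $\{\re z_j\in J\}$ has mass $O(|J|^{1/2})$ for any interval $J$. The constants are independent of $\ka$, of $u$, and of $s$ in a compact interval.

(4) If $W$ is confining and Morse and $\mu=0$, then, as $\hbar\to0$, the value of $Z_{\al,\be}(L,T)$ for $gW_\hbar$ tends to the sum over the critical points $p$ of its values for $gW^{[p]}$. The convergence is locally uniform in $g>0$.
\end{theorem}

We shall often use the following elementary fact. Suppose that $E^n_1\le E^n_2\le\cdots$, and that $\sum_je^{-TE_j^n}$ has a finite limit as $n\to\infty$ for each $T>0$. Then each $E_j^n$ has a limit $E_j\in(-\infty,\infty]$, and the sums tend to $\sum e^{-TE_j}$. Indeed, the bound at $T/2$ gives $e^{-TE^n_j}\le Cj^{-2}$. Dominated convergence therefore applies along subsequences, and a Laplace transform determines its measure.

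\begin{definition}\label{levels}
The {\em energy level} $E_j(L)$ of the Landau-Ginzburg model is the limit, as $\ka\to\infty$, of the $j$-th eigenvalue of $H_\ka$, counted with multiplicity. We denote by $E_\odd(L)$ the lower limit of the smallest eigenvalue of $H_\ka$ on odd vectors.
\end{definition}

Thus $Z_{0,\pi}(L,T)=\sum e^{-TE_j(L)}$ when $\mu=0$. In the same way the eigenvalues of each $H_\ka(\al)$ converge. Those of $H_\ka(\pi)$ converge on even and odd vectors separately, because the corresponding traces are $\frac12(Z^\ka_{\pi,\pi}\pm Z^\ka_{\pi,0})$.

\section{A gap independent of the volume}\label{gap}

In this section $\mu=0$ unless stated otherwise, and $o(1)$ refers to the limit $\ka\to\infty$ with $L$ fixed. We put
\[
c=N\pi/2 .
\]

\begin{theorem}\label{main}
Let $W$ be a confining Morse polynomial with $\nu$ critical points. Then there are $m>0$ and $L_0$ such that, for all $L\ge L_0$,
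\[
E_1(L)=\dots=E_\nu(L)=0,\qquad E_{\nu+1}(L)\ge m,\qquad E_\odd(L)\ge m .
\]
For these $L$, all the levels $E_j(L)$ are finite.
\end{theorem}

\begin{remark}
{\bf (i)\,} The bound on $E_\odd$ says that all vacua are bosonic. At weak coupling, and for one field, this is the vanishing theorem of \cite{JaWe91a}.

\no{\bf (ii)\,} We first compare the two boundary conditions for the fermions (Lemma \ref{flow}) and derive two bounds with controlled dependence on $L$ (Lemma \ref{apriori}). Then we prove the Lipschitz estimate (Proposition \ref{lipschitz}) and the finite-size criterion (Proposition \ref{doubling}). None of these uses the Morse condition. It enters only at the weakly coupled end of the family $W^s$.
\end{remark}

The periodicity in $\al$ in Theorem \ref{torus} is the massive counterpart of the spectral flow of \cite{ScSe87}. Since (\ref{twisted}) is affine in $\al$ up to a scalar, it has the following consequence.

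\begin{lemma}\label{flow}
For $W$ as in Theorem \ref{torus}, we have the inequalities of quadratic forms
\[
\tfrac12H_\ka-c/L-o(1)\ \le\ H_\ka(\pi)\ \le\ 2H_\ka+3c/L+o(1).
\]
\end{lemma}

\begin{proof}
From (\ref{twisted}),
\[
H_\ka(\al)=\tfrac12H_\ka(\al-\pi)+\tfrac12H_\ka(\al+\pi)-c/L .
\]
By periodicity, the lowest eigenvalues of $H_\ka(2\pi)$ and $H_\ka$ have the same limit. Hence $H_\ka(2\pi)\ge-o(1)$, and the case $\al=\pi$ gives the first inequality. In particular $H_\ka(\pi)\ge-c/L-o(1)$. By periodicity the same holds for $H_\ka(-\pi)$, and the case $\al=0$ gives the second inequality.
\end{proof}

In the next three statements $W$ is confining, $I$ is a compact interval, and the operators are those of $W^s$ with $s\in I$. All constants and error terms are uniform in $s$.

\begin{lemma}\label{apriori}
There is $C_1$, independent of $L$, such that:

(1) if $L\ge1$, then $\pm K\le H_\ka+C_1L$ for all $\ka\ge\ka_0(L)$;

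(2) if $L\ge16$, then $Z_{0,\pi}(L,L/16)\le C_1L^{3c}$.
\end{lemma}

\begin{proof}
(1) This is the classical use of Nelson's symmetry (see \cite{Si74}). For $\mu=\pm1$, Theorem \ref{torus} gives
\[
Z_{0,\pi}(L,1)=Z_{\pi,0}(1,L)\le Z_{\pi,\pi}(1,L)\le Z_{\pi,\pi}(1,1)^L\le e^{CL}.
\]
Hence $\Tr e^{-(H_\ka\pm K)}\le e^{CL}+1$ for large $\ka$.

(2) By Lemma \ref{flow}, $Z_{\pi,\pi}(L,T')\le e^{c(T'-T)/L}Z_{\pi,\pi}(L,T)$ when $T'\ge T$. So, for $L\le L'\le2L$,
\[
Z_{\pi,\pi}(L',L')\le e^cZ_{\pi,\pi}(L',L)=e^cZ_{\pi,\pi}(L,L')\le e^{2c}Z_{\pi,\pi}(L,L).
\]
As $2/\log2<3$, it follows that $Z_{\pi,\pi}(L,L)\le CL^{3c}$ for $L\ge1$. Finally,
\[
Z_{0,\pi}(L,\tfrac L{16})=Z_{\pi,0}(\tfrac L{16},L)\le Z_{\pi,\pi}(\tfrac L{16},L)\le e^{15c}Z_{\pi,\pi}(\tfrac L{16},\tfrac L{16}).\qedhere
\]
\end{proof}

The supercharges do not preserve the Dirichlet condition. The next lemma shows that this does no harm.

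\begin{lemma}\label{wall}
Let $u$ be a normalized eigenfunction of $H_\ka$ with eigenvalue $E\le1$. There is a scalar function $\chi\in C_c^\infty(\Omega_\ka)$ such that $v=\chi u$ satisfies
\[
\|u-v\|=o(1),\qquad \lan u,\dot Hu\ran=\lan v,\dot Hv\ran+o(1),
\]
and, for every product $Y$ of $r\le4$ supercharges,
\[
\|(H-E)Yv\|=o(1),\qquad \|Yv\|\le(2E)^{r/2}+o(1).
\]
The errors are uniform in $u$.
\end{lemma}

\begin{proof}
In $\Omega_\ka$ the function $u$ is smooth and solves $-\frac14\Delta u+\mathcal Vu=Eu$. On $\Omega_\ka$, the matrix potential $\mathcal V$, the multiplication operator $\dot H$ and the coefficients of the supercharges are bounded by a power of $\ka$. So are their derivatives of any fixed order. For a compactly supported Lipschitz function $0\le\omega\le1$, integration by parts gives
\[
\|\nabla(\omega\,\p^\ga u)\|^2\le(\ka^C+\|\nabla\omega\|_\infty^2)\textstyle\sum_{\ga'\le\ga}\|\p^{\ga'}u\|^2_{L^2(\operatorname{supp}\omega)} .
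\]
Take for $\omega$ a nested sequence of functions of $\sup|\phi|$, which has Lipschitz constant $O(\ka^{1/2})$ on $V_\ka$. By Theorem \ref{torus} (3) and induction, all partial derivatives of $u$ of order at most $5$ have $L^2$ norm $O(\ka^{-\infty})$ on the shell $0.6R_\ka\le\sup|\phi|\le0.8R_\ka$.

Let $\chi$ be the indicator function of $\{\sup|\phi|<0.7R_\ka\}$, mollified at scale $\ka^{-2}$ in each real coordinate. Its partial derivatives of order $r\ge1$ are $O(\ka^{2r})$ and are supported in the shell. We have $\|u-v\|=O(\ka^{-\infty})$, which gives the first two assertions. Since $\dim V_\ka=O(\ka)$, the vector $(H-E)Yv=Y[H,\chi]u$ also has norm $O(\ka^{-\infty})$. The last assertion follows by induction on $r$, because (\ref{squares}) gives $\|QYv\|^2\le2E\|Yv\|^2+o(1)$ for each supercharge $Q$.
\end{proof}

\begin{proposition}\label{lipschitz}
Let $e(s)$ be $\min(1,E_j(L))$ or $\min(1,E_\odd(L))$ for $W^s$. There is $C_2$, independent of $j$ and of $L\ge1$, such that
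\[
\frac1{e(s')}\le\frac1{e(s)}+C_2L|s-s'|\qquad(s,s'\in I).
\]
Here $1/0=\infty$. In particular, $e$ vanishes either everywhere or nowhere.
\end{proposition}

\begin{proof}
Let $E(s)$ be the corresponding eigenvalue of $H_\ka$. The operator depends on $s$ through a bounded analytic perturbation. Hence $E(s)$ is Lipschitz, and for almost all $s$ we have $\dot E=\lan u,\dot Hu\ran$ with $u$ a normalized eigenfunction.

Suppose that $E\le1$, and take $v$ from Lemma \ref{wall}. By (\ref{Dterm}), $\lan v,\dot Hv\ran$ is twice the real part of a sum of $16$ terms $\pm\lan Y_1v,KY_2v\ran$, where $Y_1$ and $Y_2$ together contain four supercharges. By Lemma \ref{apriori} (1) and Lemma \ref{wall},
\begin{align*}
|\lan Y_1v,KY_2v\ran|&\le\textstyle\prod_{i=1,2}\lan Y_iv,(H+C_1L)Y_iv\ran^{1/2}\\
&\le(E+C_1L)(2E)^2+o(1).
\end{align*}
Thus $e_\ka=\min(1,E)$ satisfies $|\dot e_\ka|\le C_2Le_\ka^2+o(1)$ almost everywhere, with $C_2=128(1+C_1)$. For $\tau>0$ the function $1/(e_\ka+\tau)$ therefore has Lipschitz constant at most $C_2L+o(1)\tau^{-2}$. Take upper limits as $\ka\to\infty$, and then let $\tau\to0$.
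\end{proof}

Let us say that $(W,L)$ {\em has $\nu$ even vacua} if $E_\nu(L)=0<E_\odd(L)$. This does not yet exclude further zero levels. For such $L$ we put
\[
\de(L,T)=Z_{0,\pi}(L,T)-\nu=\sum_{j>\nu}e^{-TE_j(L)},\qquad \de(L)=\de(L,L/8).
\]
Clearly $\de(L,rT)\le\de(L,T)^r$ for $r\ge1$.

\begin{proposition}\label{doubling}
There is $C_0\ge1$, depending only on $N$, with the following property. Let $W$ be confining, and suppose that $(W,L)$ has $\nu$ even vacua for all $L\ge\ell$. If $\sigma>0$ and
\begin{equation}\label{small}
C_0\,\de(L)\le e^{-\sigma L}
\end{equation}
for $\ell\le L\le8\ell$, then (\ref{small}) holds for all $L\ge\ell$. Consequently $E_{\nu+1}(L)\ge8\sigma$ for all $L\ge\ell$.
\end{proposition}

\begin{proof}
Let $T\ge\ell$, and consider the operators on the circle of length $T$. For large $\ka$ the $\nu$ lowest eigenvalues of $H_\ka$ belong to even vectors. Let $E'_1,\dots,E'_\nu$ be the limits of the $\nu$ lowest even eigenvalues of $H_\ka(\pi)$, and put $x_i=e^{-2TE'_i}$. By Lemma \ref{flow}, $0\le x_i\le e^{2c}$.

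For $n=1,2,4$, Theorem \ref{torus} (2) gives
\[
\nu+\de(2nT,T)=Z_{\pi,0}(T,2nT)=\textstyle\sum_ix_i^n+r_n ,
\]
where $r_n$ is the signed contribution of all the other eigenvalues of $H_\ka(\pi)$. Apply Lemma \ref{flow} and the min-max principle to even and odd vectors separately. This yields
\[
|r_n|\le e^{2nc}\de(T,nT)\le e^{8c}\de(T,T).
\]
The cases $n=1,2$ give
\begin{align*}
\textstyle\sum_i(x_i-1)&=\de(2T,T)-r_1,\\
\textstyle\sum_i(x_i-1)^2&=\de(4T,T)-r_2-2\de(2T,T)+2r_1 .
\end{align*}
Since $x^4-1=4(x-1)+(x-1)^2(x^2+2x+3)$, the case $n=4$ now gives
\[
\de(8T,T)\le C\bigl(\de(4T,T)+\de(2T,T)+\de(T,T)\bigr),
\]
where $C\ge1$ depends only on $c$. With $L=8T$ we obtain
\[
\de(L)\le C\bigl(\de(L/2)^2+\de(L/4)^4+\de(L/8)^8\bigr).
\]
Take $C_0=3C$. Then (\ref{small}) at $L/2$, $L/4$ and $L/8$ implies (\ref{small}) at $L$, and the first assertion follows by induction over dyadic intervals. The second follows from $e^{-LE_{\nu+1}(L)/8}\le\de(L)$.
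\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_{p,1},\dots,m_{p,N}$ be the singular values of the Hessian of $W$ at the critical point $p$, and let $m_\ast>0$ be the least of all these numbers. For $W^{[p]}$, the operator (\ref{twisted}) on the whole of $V_\ka$ is a sum of bosonic and fermionic oscillators. The fermionic frequencies are $((k+\al/L)^2+m_{p,i}^2)^{1/2}$, and the ground state is even (see (\ref{oneparticle}) below). Theorem \ref{torus} (1) and Lemma \ref{flow} therefore give two facts about $W^{[p]}$:
\begin{equation}\label{free}
Z_{0,\pi}(L,T)=\prod_{i=1}^N\ \prod_{k\in\frac{2\pi}L\Z}\coth^2\Bigl(\tfrac T2\sqrt{k^2+m_{p,i}^2}\Bigr),
\end{equation}
and the limiting odd eigenvalues of $H_\ka(\pi)$ are at least $m_\ast-c/L$.

\smallskip
\no{\em Step 1: There is $L_\ast$ such that $(W^s,L)$ has $\nu$ even vacua for all $s\in\R$ and $L\ge L_\ast$.}

Fix $\ell_0\ge1$ with $4c/\ell_0<m_\ast/2$, and consider $W_\hbar$ on the circle of length $\ell_0$. By Theorem \ref{torus} (4) and (\ref{free}), $E_\nu\to0$ as $\hbar\to0$. Likewise the lowest limiting odd eigenvalue of $H_\ka(\pi)$ tends to a value which is at least $m_\ast-c/\ell_0$. By Lemma \ref{flow} that eigenvalue is at most $2E_\odd+3c/\ell_0$. So there is $\hbar_0\le1$ such that
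\[
E_\nu<\min(1,E_\odd)\quad\text{for all }\hbar\le\hbar_0 .
\]

Suppose that $E_\nu>0$. For large $\ka$, an eigenfunction $u$ for the $\nu$-th eigenvalue of $H_\ka$ is even. Take $v$ from Lemma \ref{wall}. By (\ref{squares}), some supercharge $Q$ has $\|Qv\|^2\ge E_\nu/2-o(1)$. The vector $Qv$ is odd, and its Rayleigh quotient is $E_\nu+o(1)$. This gives $E_\odd\le E_\nu$, a contradiction.

Thus $(W_\hbar,\ell_0)$ has $\nu$ even vacua. By Proposition \ref{lipschitz}, applied to $W_\hbar$, so has $(\hbar^{-2}W^s,\ell_0)$ for every $s$. By (\ref{scaling}), so has $(W^s,\hbar^{-2}\ell_0)$. As $\hbar\le\hbar_0$ is arbitrary, we may take $L_\ast=\hbar_0^{-2}\ell_0$.

\smallskip
\no{\em Step 2: A gap at weak coupling.}

With $T=L/8$, the product (\ref{free}) tends to $1$ as $L\to\infty$. Choose $\ell_1\ge\ell_0$ such that the sum of these products over $p$ is less than $\nu+1/(4C_0)$ for all $L\ge\ell_1$. By Theorem \ref{torus} (4) and (\ref{scaling}), we can fix $\hbar\le\hbar_0$ such that $W_\hbar$ satisfies
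\[
Z_{0,\pi}(L,L/8)\le\nu+1/(2C_0)\quad\text{for }\ell_1\le L\le8\ell_1 .
\]
Put $s_0=\log\hbar$ and $\ell=\hbar^{-2}\ell_1\ge L_\ast$. Then $W^{s_0}=\hbar^2W_\hbar$ has $C_0\de(L)\le\frac12$ for $\ell\le L\le8\ell$. By Proposition \ref{doubling}, it has $E_{\nu+1}(L)\ge(\log2)/\ell$ for all $L\ge\ell$.

\smallskip
\no{\em Step 3: Moving the parameter.}

Take $C_1,C_2$ for the interval $I=[s_0,0]$. Put
\[
\ell(m)=\frac{48c}m\log\frac1m ,
\]
and let $\mathrm{Gap}(s,m)$ be the statement that $W^s$ has $E_{\nu+1}(L)\ge m$ for all $L\ge\ell(m)$. Choose $m_0\in(0,1)$ so small that $\mathrm{Gap}(s_0,m_0)$ holds, that $\ell(m_0)\ge\max(L_\ast,16)$, and that
\begin{equation}\label{entropy}
C_0C_1L^{3c}\le e^{mL/64}\quad\text{whenever }m\le m_0\text{ and }L\ge\ell(m/8).
\end{equation}
The first condition can be met by Step 2. For the last, note that at $L=\ell(m/8)$ the right hand side is $(8/m)^{6c}$, and that $L^{-3c}e^{mL/64}$ increases for $L\ge192c/m$.

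{\em We claim that, if $m\le m_0$ and $s,s'\in I$ satisfy
\begin{equation}\label{stepsize}
|s-s'|\le\frac1{8C_2\,m\,\ell(m/8)}=\frac1{3072\,c\,C_2\log(8/m)},
\end{equation}
then $\mathrm{Gap}(s,m)$ implies $\mathrm{Gap}(s',m/8)$.}

Indeed, let $\ell=\ell(m/8)$ and $\ell\le L\le8\ell$. Proposition \ref{lipschitz} with $j=\nu+1$ gives $1/e(s')\le2/m$. So $W^{s'}$ has $E_{\nu+1}(L)\ge m/2$. By Lemma \ref{apriori} (2) and (\ref{entropy}),
\[
C_0\,\de(L)\le C_0\,e^{-mL/32}Z_{0,\pi}(L,L/16)\le e^{-mL/64}.
\]
By Step 1 we may apply Proposition \ref{doubling} with $\sigma=m/64$. This proves the claim.

\smallskip
\no{\em Step 4: Reaching $s=0$.}

Apply the claim successively with $m=8^{-j}m_0$, $j=0,1,2,\dots$. The bound (\ref{stepsize}) for the $j$-th step is at least a positive constant times $1/(j+1)$. The sum of these bounds is infinite, so finitely many steps lead from $s_0$ to $0$. Hence $\mathrm{Gap}(0,m)$ holds for some $m\le m_0$, and we take $L_0=\ell(m)$. By Step 1, $E_\nu(L)=0$ and the $\nu$ lowest eigenfunctions are even for large $\ka$. Hence $E_\odd(L)\ge E_{\nu+1}(L)\ge m$.

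\smallskip
\no{\em Step 5: The levels are finite.}

Fix $L\ge L_0$ and $r\ge1$. Let $u$ be a ground state of $H_\ka$, with eigenvalue $E=o(1)$, and let $y=\re z_j$ with $k_j=0$. Divide the $y$-axis into $3r$ intervals of equal mass for $|u|^2dz$. By Theorem \ref{torus} (3), their lengths are bounded below independently of $\ka$. So there are $r$ functions $\chi(y)$, with disjoint supports and uniformly bounded Lipschitz constants, such that $\|\chi u\|^2\ge1/(3r)$. The energy of $\chi u$ is $E\|\chi u\|^2+\frac14\|\chi'u\|^2$. By the min-max principle, $E_r(L)<\infty$.
\end{proof}

\section{Relation with the $tt^\ast$ equations}\label{tt}

Let $W,\nu,m$ be as in Theorem \ref{main}, and let $L\ge L_0$. We give two consequences of the gap.

\smallskip
\no{\em (i) Correlation functions.}

Let $O$ be a bounded continuous function of finitely many smeared fields $\int\phi\cdot f\,dx$, with $f$ smooth. Its two-point function on the infinite cylinder is
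\[
\mathcal S_L(\tau)=\lim_{T\to\infty}\lim_{\ka\to\infty}\frac{\Tr\bigl(\bar Oe^{-\tau H_\ka}Oe^{-(T-\tau)H_\ka}\bigr)}{\Tr e^{-TH_\ka}}\qquad(\tau>0).
\]

\begin{corollary}
The function $\mathcal S_L$ exists. It is the Laplace transform of a positive measure on $\{0\}\cup[m,\infty)$ of mass at most $\sup|O|^2$. In particular
\[
0\le\mathcal S_L(\tau)-\mathcal S_L(\infty)\le e^{-m\tau}\sup|O|^2\quad\text{for all }L\ge L_0 .
\]
\end{corollary}

\begin{proof}
The operators $O$ and $\bar O$ insert into the integral (\ref{FK}) below a bounded factor which converges in probability. So the limit in $\ka$ exists, by the proof of Theorem \ref{torus} (1). Along a subsequence, the squared moduli of the matrix elements of $O$ between eigenfunctions converge to numbers $o_{ij}$ with $\sum_io_{ij}\le\sup|O|^2$. The numerator then tends to $\sum o_{ij}e^{-\tau E_i-(T-\tau)E_j}$. Hence $\mathcal S_L(\tau)=\nu^{-1}\sum_{j\le\nu}\sum_io_{ij}e^{-\tau E_i}$.
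\end{proof}

The constant term reflects the fact that the trace averages over $\nu$ vacua.

\smallskip
\no{\em (ii) The boundary condition at infinity.}

The nonlinear term of the $tt^\ast$ equations is the commutator of a chiral field with an adjoint chiral field, both compressed to the space of vacua. Let $\cP$ be the projection onto the $\nu$ lowest eigenfunctions of $H_\ka$, and put
\[
\Phi^i_\ka=\cP\,\Bigl(\frac1L\int_0^L\phi^i\,dx\Bigr)\,\cP\qquad(1\le i\le N).
\]

\begin{corollary}\label{commutator}
We have $\limsup_{\ka\to\infty}\|[\Phi^i_\ka,(\Phi^l_\ka)^\ast]\|\le2/(mL)$.
\end{corollary}

\begin{proof}
Let $g$ be the real or imaginary part of $L^{-1}\int\phi^i$, so that $|\nabla g|^2=1/L$. For a unit vector $u$ in the range of $\cP$, the energy of $gu$ is $\re\lan g^2u,H_\ka u\ran+1/(4L)$. The first term is $o(1)$, by Theorem \ref{torus} (3) and $E_\nu=0$. Hence $\|(1-\cP)g\cP\|^2\le1/(4mL)+o(1)$. For two such functions,
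\[
[\cP g\cP,\cP g'\cP]=\cP g'(1-\cP)g\cP-\cP g(1-\cP)g'\cP .
\]
The commutator in the statement is a combination of four of these, with coefficients of modulus one.
\end{proof}

For the model (\ref{An}) with $t=1$, Cecotti and Vafa identify $\Phi$, in a suitable orthonormal basis, with the cyclic matrix whose entries are $e^{w_i-w_{i-1}}$. This is the matrix $\be$ in section 2 of \cite{GuLi14}, and the radial variable of the Toda lattice is proportional to $L$. The commutator $[\be,\be^\ast]$ is diagonal, with entries
\[
e^{2(w_i-w_{i-1})}-e^{2(w_{i+1}-w_i)} .
\]
As $\sum w_i=0$, it tends to zero exactly when all $w_i$ do. Under this identification, which we do not prove here, Corollary \ref{commutator} gives the boundary condition $w_i\to0$ which is imposed in \cite{CeVa91} and \cite{GuLi14}.

\section{Appendix: A short construction of the partition functions}\label{appendix}

Here we prove Theorem \ref{torus}. The strategy is that of Nelson for scalar fields (see \cite{Si74}) and of Seiler \cite{Se75} for Yukawa interactions. The cancellation between bosonic and fermionic divergences is the one used in \cite{JaLeWe88},\cite{JaLe88}. We use standard properties of the Schatten norms $\|\cdot\|_p$ and of the regularized determinant $\det_2$ (see \cite{Si05}). We also use hypercontractivity (see \cite{Ja97}): a polynomial $Y$ of degree at most $D$ in Gaussian variables satisfies
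\begin{equation}\label{hyper}
\PP\bigl(|Y|>t\,(\EE|Y|^2)^{1/2}\bigr)\le C_D\exp(-t^{2/D}/C_D),
\end{equation}
and all its $L^p$ norms with $1\le p<\infty$ are comparable.

Fix $L,T,\al,\be$; constants may depend on these. Let $\rho(\phi)$ be the distance from $\phi$ to the critical set of $W$. The estimates in Lemmas \ref{convergence} and \ref{stability} will be uniform over all $(W,\mu)$ such that $\deg W\le d$, the number of critical points lies between $1$ and $M$, and
\begin{equation}\label{class}
|\mu||\phi|+\textstyle\sum_{r\ge2}|\p^rW|\le M(1+|\p W|)^\theta,\qquad \rho\le M(1+|\p W|),
\end{equation}
for fixed $d$, $M$ and $\theta<1$. Each family in Theorem \ref{torus} is of this kind. For $gW_\hbar$ with $\hbar\le1$, the second inequality holds because a confining Morse polynomial satisfies $\rho\le C|\p W|$, and this inequality is unchanged by the rescaling. Taylor expansion at a nearest critical point gives
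\begin{equation}\label{taylor}
|\mu||\zeta|+\textstyle\sum_{r\ge1}|\p^rW(\zeta)|\le C(1+\rho(\zeta))^d\qquad(\zeta\in\C^N).
\end{equation}

\smallskip
\no{\em (i) The functional integral.}

Let $\La=\R/T\Z\times\R/L\Z$. Write $q=(q_0,q_1)$ for its momenta, and $\lan q\ran=(1+|q|^2)^{1/2}$. Let $X$ be the $\C^N$-valued circularly symmetric Gaussian field on $\La$ whose components are independent, with covariance $\cC=(-\Delta)^{-1}$ on functions of mean zero. Put
\[
X_\ka=\Pi_\ka X,\qquad \cC_\ka=\Pi_\ka\cC,\qquad \phi_\ka=\zeta+X_\ka\quad(\zeta\in\C^N).
\]
We use the same letter for a Fourier multiplier and its kernel. With $y=T/L$, summation over $q_0$ gives
\begin{equation}\label{variance}
\begin{split}
\cC_\ka(0)&=\frac y{12}+\frac1{2\pi}\sum_{n=1}^\ka\frac{\coth\pi ny}n\\
&=\frac1{2\pi}\Bigl(\log\frac\ka L+\ga_E+\log\frac L{\eta(iy)^2}\Bigr)+O(1/\ka),
\end{split}
\end{equation}
where $\ga_E$ is Euler's constant and $\eta$ is Dedekind's function. The increments of $X_\ka$ over a distance $r$ have variance at most $C\ka^2r$. Dudley's bound therefore gives $\EE\sup|X_\ka|\le C\log\ka$, and Gaussian concentration gives
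\begin{equation}\label{sup}
\PP(\sup|X_\ka|\ge R_\ka/4)=O(\ka^{-\infty}).
\end{equation}
Let $\cG_\ka$ be the event $\sup_\La|\phi_\ka|<R_\ka$.

Define $\bar\jmath$ by $e_{\bar\jmath}=\bar e_j$, and regard $a_j$ and $b^\ast_{\bar\jmath}$ as the annihilation operators. Then the fermionic part of (\ref{twisted}) is the second quantization of
\begin{equation}\label{oneparticle}
h=\begin{pmatrix}-k-\al/L&-f^\ast\\-f&k+\al/L\end{pmatrix},\qquad k=-i\p_x,\quad f=\Pi_\ka\,\p^2W(\phi)\,\Pi_\ka,
\end{equation}
on $V_\ka\oplus V_\ka$. Half-filled states are even. By the Feynman-Kac formula, a loop $\phi_\ka$ receives the fermionic weight $\det(1+U)$ if $\be=\pi$, and $(-1)^{\dim V_\ka}\det(1-U)$ if $\be=0$. Here $U$ is the monodromy of $\p_t+h$.

The ratio of this weight to its value at $f=0$ is $\det_2(1+(\p_t+h_0)^{-1}h_1)$, where $h_0,h_1$ are the diagonal and off-diagonal parts of $h$, and the boundary condition is $\psi(T)=e^{i\be}\psi(0)$. To see this, multiply $h_1$ by a parameter. Both logarithmic derivatives in that parameter are the time integral of the trace of $h_1$ times the Green's function on the diagonal. The jump of the Green's function and the term subtracted in $\det_2$ contribute nothing, because $h_1$ is off-diagonal.

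After conjugation by $e^{i\be t/T}$, the ratio becomes $\det(1+S_\ka f^\ast S_\ka^\ast f)$. Here $S_\ka=\Pi_\ka S$, and $S$ has the symbol
\[
\sigma(q+q_\ast),\qquad \sigma(q)=(iq_0-q_1)^{-1},\quad q_\ast=(\be/T,\al/L).
\]
Note that $q+q_\ast$ never vanishes. Write $S=\mathcal U|S|$ with $\mathcal U$ unitary, and put
\begin{gather*}
B_\ka=|S_\ka|^{1/2}\,\p^2W(\phi_\ka)\,|S_\ka|^{1/2},\qquad G_\ka=\mathcal UB_\ka^\ast\,\mathcal U^\ast B_\ka,\\
A_\ka=\int_\La|\Pi_\ka\p W(\phi_\ka)|^2-\Tr G_\ka+\mu\int_\La\bigl(|\phi_\ka|^2-\tfrac N{2\pi}\log\tfrac\ka L\bigr).
\end{gather*}
The operator $G_\ka$ is of trace class, with the same nonzero eigenvalues as $S_\ka f^\ast S_\ka^\ast f$. We obtain
\begin{equation}\label{FK}
Z^\ka_{\al,\be}=\mathfrak z_\ka^N\int_{\C^N}\EE[1_{\cG_\ka}F_\ka]\,d\zeta,\qquad F_\ka={\det}_2(1+G_\ka)\,e^{-A_\ka},
\end{equation}
where the free fields contribute
\[
\mathfrak z_\ka=\frac{e^{-y\al^2/2\pi}}{\pi y}\ \frac{\prod_{|n|\le\ka}\bigl(2\cosh(2\pi ny+\al y)-2\cos\be\bigr)}{\prod_{0<|n|\le\ka}\bigl(2\cosh(2\pi ny)-2\bigr)} .
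\]
By the product formula for Jacobi's theta function, $\mathfrak z_\ka$ tends to
\begin{equation}\label{theta}
\mathfrak z=\frac{e^{-y\al^2/2\pi}}{\pi y\,\eta(iy)^6}\,\Bigl|\vartheta_1\Bigl(\frac{\be+i\al y}{2\pi}\,\Big|\,iy\Bigr)\Bigr|^2 .
\end{equation}

\smallskip
\no{\em (ii) Cancellation of the divergences.}

\begin{lemma}\label{convergence}
There is $\eps>0$ such that, for $\la\le\ka$,
\begin{align*}
\EE|A_\ka|^2+\EE\|G_\ka\|_2^2&\le C(1+\rho(\zeta))^C,\\
\EE|A_\ka-A_\la|^2+\EE\|G_\ka-G_\la\|_2^2&\le C\la^{-\eps}(1+\rho(\zeta))^C .
\end{align*}
\end{lemma}

\begin{proof}
Say that a sequence of kernels $J_\ka$ has {\em order $a$} if for each $\eps>0$ there is $\eps'>0$ with
\[
|\hat J_\ka(q)|\le C\lan q\ran^{\eps-a},\qquad|\hat J_\ka(q)-\hat J_\la(q)|\le C\la^{-\eps'}\lan q\ran^{\eps-a}\quad(\la\le\ka).
\]
If $a,b\le2<a+b$, the pointwise product of kernels of orders $a$ and $b$ has order $a+b-2$. This follows from
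\[
\textstyle\sum_{q'}\lan q'\ran^{\eps-a}\lan q-q'\ran^{\eps-b}\le C\lan q\ran^{2+2\eps-a-b}\quad\text{for small }\eps .
\]
Thus every power of $\cC_\ka$ has order $2$. The kernel $S^0_\ka=-(\p_t-i\p_x)\cC_\ka$ has the symbol $\sigma(q)$ at the nonzero momenta below the cutoff. So $S_\ka$ and $S_\ka^0$ have order $1$, and their difference has order $2$. It follows that $|S_\ka|^2-|S^0_\ka|^2$ has order $1$.

We have
\[
\Tr G_\ka=\iint|S_\ka(x'-x)|^2\,\lan\p^2W(\phi_\ka(x)),\p^2W(\phi_\ka(x'))\ran ,
\]
where $x,x'$ now denote points of $\La$. By Wick's theorem, the first two terms of $A_\ka$ add up to
\begin{equation}\label{wick}
\sum_{r\ge0}\frac1{r!}\iint J_{r,\ka}(x'-x)\,\wick{\lan\p^{r+1}W(\phi_\ka(x)),\p^{r+1}W(\phi_\ka(x'))\ran},
\end{equation}
where $J_{r,\ka}(x)=\Pi_\ka(x)\,\cC_\ka(x)^r-r|S_\ka(x)|^2\cC_\ka(x)^{r-1}$. For $r\ge1$ the two terms of $J_{r,\ka}$ diverge separately. But $-\Delta\cC_\ka=\Pi_\ka-1/|\La|$ and $|\nabla\cC_\ka|^2=|S_\ka^0|^2$, so
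\begin{equation}\label{cancel}
J_{r,\ka}=-\frac{\Delta(\cC_\ka^{r+1})}{r+1}+\frac{\cC_\ka^r}{|\La|}-r\bigl(|S_\ka|^2-|S_\ka^0|^2\bigr)\cC_\ka^{r-1}.
\end{equation}
Hence $J_{r,\ka}$ has order $0$.

Expand (\ref{wick}) in powers of $X_\ka$. The coefficients are bounded by (\ref{taylor}). Each term has the form
\[
I_\ka=\iint J_\ka(x'-x)\,\wick{\overline{M_\ka(x)}M'_\ka(x')},
\]
where $J_\ka$ has order $0$ and $M_\ka,M_\ka'$ are holomorphic monomials in $X_\ka$ of degrees $n,n'$. Let $g_\ka(q)$ be the product of the Fourier coefficients of $\cC_\ka^n$ and $\cC_\ka^{n'}$. Only $X$ and $\bar X$ can be contracted, so $\EE|I_\ka|^2$ is a constant times $\sum|\hat J_\ka|^2g_\ka$, and $\EE|I_\ka-I_\la|^2$ is the same constant times
\[
\textstyle\sum_q\bigl(|\hat J_\ka|^2(g_\ka-g_\la)+|\hat J_\ka-\hat J_\la|^2g_\la\bigr)\le C\la^{-\eps'}\sum_q\lan q\ran^{-3}.
\]
The last term of $A_\ka$ is $\mu(|\La||\zeta|^2+\mathcal N_\ka)$ plus a constant which converges by (\ref{variance}). Here $\mathcal N_\ka=\int\wick{|X_\ka|^2}$ is again of the form $I_\ka$. This proves the bounds for $A_\ka$.

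Let $\lan D\ran$ be the multiplier $\lan q\ran$. The Kato-Seiler-Simon inequality $\|g(x)h(D)\|_8\le C\|g\|_{L^8}\|h\|_{\ell^8}$ gives $\|\lan D\ran^{-0.3}g\lan D\ran^{-0.3}\|_4\le C\|g\|_{L^4}$. Let $g^{(j)}$ be the part of $g$ with momenta $2^j\le\lan q\ran<2^{j+1}$. In each nonzero matrix element of $g^{(j)}$, one of the two momenta has $\lan q\ran\ge2^{j-1}$. Hence
\[
\|\lan D\ran^{-0.4}g\lan D\ran^{-0.4}\|_4\le C\textstyle\sum_j2^{-j/10}\|g^{(j)}\|_{L^4}.
\]
The covariances of $M_\ka$ and of $M_\ka-M_\la$ are multiples of $\cC_\ka^n$ and of $\cC_\ka^n-\cC_\la^n$. At each point their $j$-th parts therefore have second moments at most $C2^{\eps j}$ and $C\la^{-\eps'}2^{\eps j}$. Hypercontractivity gives the corresponding fourth moments. Finally $|S|^{1/2}\le C\lan D\ran^{-1/2}$ and $\|\lan D\ran^{-0.1}(\Pi_\ka-\Pi_\la)\|\le C\la^{-0.1}$. So $\EE\|B_\ka\|_4^4$ and $\EE\|B_\ka-B_\la\|_4^4$ satisfy bounds of the stated form. H\"older's inequality gives those for $G_\ka$.
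\end{proof}

Thus $A_\ka$ and $G_\ka$ have limits $A$ and $G$. As $\det_2$ is Lipschitz on bounded sets of Hilbert-Schmidt operators, $F_\ka$ tends to $F=\det_2(1+G)e^{-A}$ in probability. The convergence is uniform when $\rho(\zeta)$ is bounded.

\smallskip
\no{\em (iii) Stability.}

\begin{lemma}\label{stability}
For $\ka\ge2d$ we have $(\EE[1_{\cG_\ka}|F_\ka|^2])^{1/2}\le Ce^{-\rho(\zeta)}$. The same bound holds for $(\EE|F|^2)^{1/2}$.
\end{lemma}

\begin{proof}
Let $2d\le\la\le\ka$. For $z=z'+z''$ we have
\[
\log|(1+z)e^{-z}|\le\min(2|z|,\tfrac12|z|^2)\le4|z'|+2|z''|^2 .
\]
The nonzero eigenvalues of $G_\ka$ are its diagonal entries in an orthonormal Schur system. Splitting these entries according to $G_\ka=G_\la+(G_\ka-G_\la)$, we get
\[
\log|{\det}_2(1+G_\ka)|\le4\|G_\la\|_1+2\|G_\ka-G_\la\|_2^2 .
\]
With norms of functions taken in $L^2(\La)$, it follows that
\begin{multline}\label{nelson}
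\log|F_\ka|\le-\|\Pi_\la\p W(\phi_\la)\|^2+5\|G_\la\|_1+|\mu|\|\phi_\la\|^2+C\log\la\\
+2\|G_\ka-G_\la\|_2^2+|A_\ka-A_\la| .
\end{multline}

The Cauchy-Schwarz inequality in momentum space gives
\[
\|G_\la\|_1\le\|B_\la\|_2^2\le C\|\p^2W(\phi_\la)\|^2\textstyle\sum_q|\hat S_\la(q)|^2\le C\|\p^2W(\phi_\la)\|^2\log\la .
\]
By (\ref{class}) and Young's inequality,
\begin{equation}\label{yukawa}
5\|G_\la\|_1+|\mu|\|\phi_\la\|^2\le\tfrac14\|\p W(\phi_\la)\|^2+C(\log\la)^C .
\end{equation}

Next we remove the projection in the first term of (\ref{nelson}). Let $\la'=\lfloor\la/d\rfloor$ and $\xi=X_\la-X_{\la'}$. Then $(1-\Pi_\la)\p W(\phi_{\la'})=0$. Taylor expansion at $\phi_\la$ gives
\[
|\p W(\phi_\la)-\p W(\phi_{\la'})|\le C(1+|\p W(\phi_\la)|)^\theta(1+|\xi|)^d .
\]
Hence, for an integer $d'\ge d/(1-\theta)$,
\begin{equation}\label{projection}
\|(1-\Pi_\la)\p W(\phi_\la)\|^2\le\tfrac14\|\p W(\phi_\la)\|^2+C\,\Xi,\quad \Xi=\int_\La(1+|\xi|^2)^{d'} .
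\end{equation}
By (\ref{variance}), the variance of $\xi$ is bounded independently of $\la$. So $\EE\,\Xi\le C$. By Wick's theorem, the variance of $\Xi$ is at most $C\int|\cC_\la-\cC_{\la'}|\le C\la^{-\eps}$.

Finally, $\rho(\phi_\la)^2\ge\frac12\rho(\zeta)^2-|X_\la|^2$. So (\ref{class}) gives, for small $\ga>0$,
\begin{equation}\label{zeromode}
\tfrac12\|\p W(\phi_\la)\|^2\ge\tfrac12\ga|\La|\rho(\zeta)^2-\ga\mathcal N_\la-C\log\la .
\end{equation}
We take $4\ga<\min_{q\ne0}|q|^2$. Then $\EE e^{4\ga\mathcal N_\ka}$ is bounded in $\ka$, because $\sum_{q\ne0}|q|^{-4}<\infty$.

Put $\Theta=\log|F_\ka|+\frac12\ga|\La|\rho(\zeta)^2-\ga\mathcal N_\ka$. Inequalities (\ref{nelson})--(\ref{zeromode}) give
\begin{gather*}
\Theta\le C(\log\la)^C+Y_\la,\\
Y_\la=2\|G_\ka-G_\la\|_2^2+|A_\ka-A_\la|+\ga|\mathcal N_\ka-\mathcal N_\la|+C|\Xi-\EE\,\Xi| .
\end{gather*}
Each term of $Y_\la$ is the modulus of a Gaussian polynomial of bounded degree, with $L^2$ norm at most $C\la^{-\eps}(1+\rho(\zeta))^C$ for some $\eps>0$.

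Choose a large exponent $b$, and then a large $t_0$. Let $t\ge t_0+\rho(\zeta)$. If $t^b\le\ka$, take $\la=\lfloor t^b\rfloor$. Then (\ref{hyper}) gives
\[
\PP(\Theta>t)\le\PP(Y_\la>1)\le Ce^{-t^2}.
\]
If $t^b>\ka$, take $\la=\ka$, so that only the last term of $Y_\la$ remains. The operator $\Pi_{\la'}$ has norm $O(\log\ka)$ on $L^\infty$, so on $\cG_\ka$ we have $|\xi|=|(1-\Pi_{\la'})\phi_\ka|\le C(\log\ka)^3$. Hence $\Theta\le C(\log\ka)^C\le t$ on $\cG_\ka$.

It follows that $\EE[1_{\cG_\ka}e^{4\Theta}]\le Ce^{4\rho(\zeta)}$. By H\"older's inequality,
\[
(\EE[1_{\cG_\ka}|F_\ka|^2])^{1/2}\le C\exp\bigl(\rho(\zeta)-\tfrac12\ga|\La|\rho(\zeta)^2\bigr)\le Ce^{-\rho(\zeta)} .
\]
The bound for $F$ follows from (\ref{sup}) and Fatou's lemma.
\end{proof}

\smallskip
\no{\em (iv) Passage to the limit.}

\begin{proof}[Proof of Theorem \ref{torus}]
(1) By (\ref{sup}) and Lemmas \ref{convergence} and \ref{stability}, $1_{\cG_\ka}F_\ka$ tends to $F$ in $L^1(d\zeta\,d\PP)$. The convergence is uniform on any family satisfying (\ref{class}) whose critical points stay bounded. Hence
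\begin{equation}\label{limit}
Z_{\al,\be}(L,T)=\mathfrak z^N\int_{\C^N}\EE F\,d\zeta .
\end{equation}
If $W$ is quadratic with Hessian $f$, then $F_\ka$ is a convergent constant times $\exp(-|\La||f\zeta|^2-\int\wick{|fX_\ka|^2})$. The random factor is bounded in $L^2$. So the factor $1_{\cG_\ka}$, which represents the Dirichlet condition, can be omitted.

(2) The kernels $S$ and $S^0$ lie in $L^p$ for $p<2$, while $\cC$ and $S-S^0$ lie in $L^p$ for all $p<\infty$. The limit of (\ref{cancel}) is therefore given by the same formula without the cutoff, with products taken pointwise. The limits $A$ and $G$ are the Wiener chaos expansions built from these kernels. They no longer distinguish a direction in $\La$.

Adding a momentum of $\La$ to $q_\ast$ conjugates the operators $S$ and $G$ by a character. It leaves the function $|S(x)|^2$ unchanged. Hence $F$ is $2\pi$-periodic in $\al$ and in $\be$. The rotation $(t,x)\mapsto(x,-t)$ exchanges $L$ and $T$, replaces $(\al,\be)$ by $(-\be,\al)$, and multiplies $\sigma$ by $-i$. This factor affects neither $G$ nor $|S(x)|^2$. The constant $L/\eta(iy)^2$ in (\ref{variance}) is symmetric in $L$ and $T$, since $\eta(i/y)^2=y\,\eta(iy)^2$. So the integral in (\ref{limit}) has the required symmetries. So has (\ref{theta}), by the identities
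\begin{align*}
|\vartheta_1(v+iy\,|\,iy)|^2&=e^{2\pi y+4\pi\operatorname{Im}v}\,|\vartheta_1(v\,|\,iy)|^2,\\
|\vartheta_1(v/iy\,|\,i/y)|^2&=y\,e^{2\pi\re(v^2)/y}\,|\vartheta_1(v\,|\,iy)|^2 .
\end{align*}

(3) Let $g\ge0$ be a measurable function on $V_\ka$. By the Feynman-Kac formula with $T=1$ and Lemma \ref{stability},
\[
\lan u,gu\ran\le e\Tr(ge^{-H_\ka})\le C\int_{\C^N}e^{-|\zeta|}\bigl(\EE\,g(\phi_\ka(0,\cdot))^2\bigr)^{1/2}d\zeta .
\]
The first assertion follows from (\ref{sup}), since the region $|\zeta|\ge R_\ka/4$ contributes $O(\ka^{-\infty})$. The others hold because, for fixed $\zeta$, the coordinate $z_j$ of $\phi_\ka(0,\cdot)$ is Gaussian, with mean $O(|\zeta|)$ and with a positive variance independent of $\ka$.

(4) Let $\hbar\to0$ and $g\to g_0>0$, and use (\ref{limit}) for $gW_\hbar$. By Lemma \ref{stability}, the region $\rho(\zeta)>r$ contributes $O(e^{-r/2})$, uniformly in $\hbar$. For small $\hbar$ its complement consists of $\nu$ disjoint balls $\zeta=p/\hbar+\zeta'$, $|\zeta'|\le r$. On such a ball the derivatives of $gW_\hbar$ at $\zeta$, of all positive orders, tend to those of $g_0W^{[p]}$ at $\zeta'$. Now $A$ and $G$ are polynomials in these derivatives and their conjugates, with random coefficients independent of $W$. Hence $F$ converges in probability, and in $L^1$ by Lemma \ref{stability}. Integrate over $\zeta'$ and let $r\to\infty$.
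\end{proof}

\end{document}
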